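\documentclass[12pt,reqno]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Singular sets of solutions to Hessian quotient equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine where an admissible viscosity solution of $\frac{\s_k}{\s_l}(D^2u)=f(x)$ fails to be $C^2$, for all $0\le l<k\le n$ and positive $f\in C^{1,1}$. No convexity or semiconvexity is assumed. A point is singular if and only if it lies on a $k$-concave set on which $u$ is affine. This extends the description of Monge--Amp\`ere singularities due to Pogorelov and Caffarelli. When $k-l=3$, and in particular for the $\s_3$ equation, these sets can be taken to be minimal of dimension $n-k+1$ in the viscosity sense. Conversely, when $k-l\ge3$, every minimal submanifold of dimension $n-k+1$ occurs locally. The proof rests on a Cauchy--Schwarz inequality for matrices in the G\aa rding cone.
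\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

This paper concerns admissible solutions of
\begin{equation}\label{eq}
\frac{\s_k}{\s_l}(D^2u)=f(x)>0,\qquad \la(D^2u)\in\Gamma_k,
\end{equation}
where $0\le l<k\le n$ and $k\ge2$. The case $l=0$ is the $k$-Hessian equation. A point is called \emph{singular} if $u$ is not $C^2$ in any neighborhood of it. Our aim is to characterize the singular points, and hence to identify the only obstruction to the interior Hessian estimate.

For $k-l\le2$ the estimate is now known to hold. For the $\s_2$ equation it was proved by Heinz \cite{Heinz} in dimension two, Warren and Yuan \cite{WY} in dimension three, Shankar and Yuan \cite{SY} in dimension four, and Li and Wu \cite{LW1} in all dimensions. For quotients, Lu \cite{Lu} treated $k=n$, and Dong and Zhang \cite{DZ} treated semiconvex solutions with variable right-hand side. For constant $f$, Qiu and Yan \cite{QY} and Li and Wu \cite{LW2} then removed the semiconvexity.

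For $k-l\ge3$ singular solutions exist, by the examples of Pogorelov \cite{Pog}, Urbas \cite{Urb1} and Lu \cite{Lu}. In these examples the solution is affine along a piece of an affine subspace. For the Monge--Amp\`ere equation such flat pieces account for every singularity. Indeed, by Pogorelov's estimate and Caffarelli's localization theorem \cite{Caf}, a solution is regular except where it agrees with a supporting plane on a convex set without interior extreme points. For $k<n$ solutions need not be convex, and to our knowledge no such description has been available. Urbas \cite{Urb2} obtained regularity under additional integrability of the Hessian. Chou and Wang \cite{CW} proved that a solution of the $k$-Hessian equation is regular wherever it can be cut from above by a $k$-convex function. The geometric meaning of this strict $k$-convexity was studied for $k=2$ by Mooney \cite{Moo1,Moo2}, who related it to minimal surfaces. See also \cite{CLZ} for convex solutions when $k=3$.

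The sets that replace Caffarelli's convex sets are defined by a maximum principle, in the spirit of S\l odkowski \cite{Slo}. Put $d=n-k+1$. A relatively closed subset $\Sigma$ of an open set is \emph{$k$-concave} if
\[
D^2\varphi(x)\notin\Gamma_k\quad\text{whenever $\varphi\in C^2$ and $\varphi|_\Sigma$ has a local maximum at $x$.}
\]
We call $\Sigma$ a \emph{minimal set of dimension $d$} if, at every such $x$, the sum of the $d$ smallest eigenvalues of $D^2\varphi(x)$ is nonpositive. These are the $(d,0)$-subsets of White \cite{White}. They include the supports of stationary $d$-varifolds, and a smooth $d$-dimensional submanifold is one exactly when its mean curvature vanishes. Minimal sets of dimension $d$ are $k$-concave. A nonempty $k$-concave set reaches the boundary and has positive $\mathcal H^d$ measure near each of its points (Lemma \ref{sets}).

The following inequality takes over the role of convexity. We write $A\cdot M=\tr(AM)$ and $N(M)=\max\{0,-\la_{\min}(M)\}$. Let $\cA$ be the set of symmetric matrices $A$ with $\tr A=1$ and $A\cdot M\ge0$ for all $M\in\Gamma_k$.

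\begin{lem}\label{key}
Let $A\in\cA$, $M\in\overline\Gamma_k$ and $N=N(M)$. Suppose that $|z|\le2$ and that the projection of $z$ onto $\ker A$ has length at least $\delta>0$. There is a constant $C_\delta=C(n,k,\delta)$ such that
\[
S:=\langle Mz,z\rangle+C_\delta\,A\cdot M\ \ge\ \tfrac12\big(\langle Mz,z\rangle+2N|z|^2\big)\ge0
\]
and
\begin{equation}\label{CS}
\langle AMz,Mz\rangle+N^2\le C_\delta\,S\,(A\cdot M).
\end{equation}
\end{lem}

For $M\ge0$, \eqref{CS} follows from the Cauchy--Schwarz inequality. For indefinite $M$ we derive it from a scale-invariant form of the uniform ellipticity after the Lewy--Legendre transform, which was used in \cite[Lemma 2.3]{DZ}.

Our argument starts from a Pogorelov estimate as in \cite{CW,QY}, with the relaxed subsolutions of Guan \cite{Guan} and Sz\'ekelyhidi \cite{Sze} as barriers. At a singular point no barrier exists. The Hahn--Banach theorem then yields a degenerate linear operator and a Green measure for it. This duality is familiar from the theory of hulls \cite{DS,HL}. The new step is to show that $u$ is affine on the support of the Green measure. For this we average difference quotients of the function $u+(y-x)\cdot Du$ of Guan and Qiu \cite{GQ} over many scales. By Lemma \ref{key}, the averages are almost subsolutions and have vanishing energy. Below, $\partial u$ denotes Clarke's generalized gradient \cite{Cla}.

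\begin{thm}\label{main}
Let $f\in C^{1,1}(B_1)$ be positive, and let $u$ be a viscosity solution of \eqref{eq} in $B_1\subset\R^n$. A point $x_0\in B_1$ is singular if and only if there are a $k$-concave set $\Sigma\subset B_1$ containing $x_0$ and an affine function $L$ such that
\[
u=L\quad\text{on }\Sigma.
\]
In that case $\Sigma$ and $L$ can be chosen so that $DL\in\partial u(x)$ for all $x\in\Sigma$ and, if $k-l=3$, so that $\Sigma$ is a minimal set of dimension $n-k+1$. If $k-l\le2$, there are no singular points.
\end{thm}

Thus even a nonconvex solution is singular only where one plane is tangent to its graph along a large set. Equivalently, we have the following interior estimate.

\begin{cor}\label{cor}
Given $\delta\in(0,1)$ and $K\ge1$, there is $C=C(n,k,\delta,K)$ with the following property. Let $u\in C^4(B_1)$ solve \eqref{eq} with $\|u\|_{L^\infty}+\|f\|_{C^2}+\|1/f\|_{L^\infty}\le K$. Then either $|D^2u(0)|\le C$, or there are a $k$-concave set $\Sigma\subset B_1$ containing $0$ and an affine function $L$ such that $|u-L|\le\delta$ on $\Sigma\cap B_{1-\delta}$.
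\end{cor}

In contrast with the Monge--Amp\`ere case, the sets $\Sigma$ can be curved.

\begin{thm}\label{curved}
Let $k-l\ge3$, and let $\Sigma\ni0$ be any smooth minimal submanifold of $\R^n$ of dimension $n-k+1$. In some ball $B_\rho$ there is a viscosity solution of \eqref{eq} with $f\equiv1$ such that
\[
u=0\ \text{ on }\Sigma,\qquad u\ge c\,\dist(\cdot,\Sigma)^{2-\frac2{k-l}},\quad c>0 .
\]
In particular, every point of $\Sigma\cap B_\rho$ is singular, and $\Sigma\cap B_\rho$ is exactly the contact set of $u$ with a supporting plane.
\end{thm}

\begin{rem}
The last sentence of Theorem \ref{main} is a by-product which recovers the estimates quoted above; the results of this paper concern $k-l\ge3$. We prove no regularity for the sets $\Sigma$ in Theorem \ref{main}, and Theorem \ref{curved} does not exclude further singular points off $\Sigma$.
\end{rem}

Section \ref{sec:2} contains the algebra, including Lemma \ref{key}, and two properties of $k$-concave sets. The Pogorelov estimate and the duality argument are in Section \ref{sec:3}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec:4}, and Theorem \ref{curved} in Section \ref{sec:5}.

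\section{Preliminaries}\label{sec:2}

\subsection{Symmetric functions}
Recall that $\Gamma_k=\{\la\in\R^n:\s_1,\dots,\s_k>0\}$. The same symbol denotes the corresponding convex cone of symmetric matrices. We order $\la_1\ge\dots\ge\la_n$, write $\s_{j;i}$ for $\s_j$ with $\la_i$ deleted, and set
\[
Q_j=\s_j/\s_{j-1},\qquad F=(\s_k/\s_l)^{1/(k-l)}.
\]
The function $F$ is concave, elliptic and homogeneous of degree one on $\Gamma_k$, and it tends to zero on $\partial\Gamma_k$. In this section $c$ and $C$ depend only on $n$ and $k$ unless stated otherwise. The following facts about $\la\in\overline\Gamma_k$ are standard; see \cite{CW,Tru1}.
\begin{enumerate}[(P1)]
\item $\la_k+\dots+\la_n\ge0$. Hence $\la_k\ge0$ and $N\le C\la_k$.
\item $\s_j\ge\la_1\cdots\la_j$ for $j<k$, and $\s_j\le C\la_1\cdots\la_j$ for $j\le k$.
\item $\s_k\ge\la_1\cdots\la_{k-1}(\la_k-CN)$. Hence $\la_k\le CN$ on $\partial\Gamma_k$.
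\item On $\Gamma_k$ we have $Q_1\ge\dots\ge Q_k>0$, each $Q_j$ is increasing in every $\la_i$, and $\sum_i\partial_iQ_k\le n-k+1$.
\end{enumerate}
Let $\gamma(M)=\sup\{s:M-sI\in\Gamma_k\}$. Every $A\in\cA$ is nonnegative, and by (P4),
\begin{equation}\label{gamma}
A\cdot M\ge\gamma(M)\ge cQ_k(M),\qquad A\in\cA,\ M\in\Gamma_k.
\end{equation}

Versions of the next lemma for $k-l\le2$ appear in \cite{DZ,QY,LW2}.

\begin{lem}\label{ell}
{\rm(i)} On $\Gamma_k$ we have $\partial_iF\ge cF^2/(F+\la_i^+)^2$.

{\rm(ii)} Let $\la\in\partial\Gamma_k$ with $N>0$. Then $\s_{k-1}>0$, and the normal $\nu_i=\s_{k-1;i}/\sum_j\s_{k-1;j}$ satisfies
\[
\nu_i\ge\frac{cN^2}{(N+\la_i^+)^2},\qquad \sum_i\nu_i\la_i^2\le CN^2 .
\]
\end{lem}

\begin{proof}
(i) By the Newton--Maclaurin inequality,
\[
\partial_i\log\frac{\s_k}{\s_l}=\frac{\s_{k-1;i}\s_{l;i}-\s_{k;i}\s_{l-1;i}}{\s_k\s_l}\ge\frac{c}{Q_k}\,\frac{\s_{k-1;i}}{\s_{k-1}}\,\frac{\s_{l;i}}{\s_l}.
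\]
For $j<k$, the inequality $\partial_iQ_{j+1}\ge0$ reads $\s_{j-1;i}\le\s_{j;i}/Q_{j+1}$. Hence $\s_j\le\s_{j;i}(1+\la_i^+/Q_{j+1})$. Since $Q_k\le F\le Q_{l+1}$, we obtain
\[
\partial_i\log F\ge\frac{c}{Q_k+\la_i^+}\cdot\frac{Q_{l+1}}{Q_{l+1}+\la_i^+}\ge\frac{cF}{(F+\la_i^+)^2}.
\]

(ii) By (P1) and (P2), $\la_k>0$ and $\la\in\Gamma_{k-1}$. Write $\la=(\la',-N)$. From $\s_j(\la')=\s_j(\la)+N\s_{j-1}(\la')$ we get $\la'\in\Gamma_k$ and $Q_k(\la')=N$. Differentiating $\s_k(\la)=\s_{k-1}(\la')(Q_k(\la')+\la_n)$ gives $\nu_i/\nu_n=\partial_iQ_k(\la')$ for $i<n$. As $\nu_n\ge1/n$, the lower bound follows from (i) in $n-1$ variables with $l=k-1$. Finally,
\[
\sum_i\s_{k-1;i}\la_i^2=-(k+1)\s_{k+1}\le C\la_1\cdots\la_{k-1}\la_k^2\le C\s_{k-1}N^2
\]
by (P1)--(P3), while $\sum_j\s_{k-1;j}=(n-k+1)\s_{k-1}$.
\end{proof}

If $\tilde M\in\partial\Gamma_k$ and $N(\tilde M)>0$, the matrix $\tilde A$ with eigenvalues $\nu_i$ in an eigenbasis of $\tilde M$ supports $\Gamma_k$ at $\tilde M$. That is, $\tilde A\in\cA$ and $\tilde A\cdot\tilde M=0$.

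\begin{proof}[Proof of Lemma \ref{key}]
\textit{Step 1.} We claim that, in an eigenbasis of $M$,
\begin{equation}\label{diag}
A_{ii}\la_i^2\le C\big(\la_i^+\,A\cdot M+N^2\big).
\end{equation}
This is clear if $\la_i\le0$. Otherwise let $\hat M=M-\frac12\la_i\,e_i\otimes e_i$ and $s=-\gamma(\hat M)$. Since $A\cdot\hat M\ge-s$, it suffices to show $s\le CN^2/\la_i$. Suppose $s>0$, and let $\tilde M=\hat M+sI\in\partial\Gamma_k$. Then $N(\tilde M)\le N$ and $\tilde M_{ii}\ge\la_i/2$. If $N(\tilde M)=0$, then $\tilde M$ has $d$ zero eigenvalues, so $M$ has $d$ eigenvalues equal to $-s$, contrary to (P1). Thus Lemma \ref{ell}(ii) applies to $\tilde M$, and
\[
0\le\tilde A\cdot M=\tfrac12\tilde A_{ii}\la_i-s\le CN^2/\la_i-s.
\]

\textit{Step 2.} Let $e\in\ker A$ be a unit vector with $z\cdot e\ge\delta$, and put $Z=\langle Mz,z\rangle+2N|z|^2$. We claim that
\begin{equation}\label{Ngain}
\delta^2N^2\le CZ\,(A\cdot M).
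\end{equation}
Assume $N>0$, and set
\[
R=(M+2NI)^{-1},\qquad t=\frac1{\langle Re,e\rangle},\qquad M'=M+t\,e\otimes e,\qquad s=\gamma(M').
\]
Then $t\ge N$, and $1/t\ge\delta^2/Z$ by the Cauchy--Schwarz inequality. Also $0\le s\le A\cdot M'=A\cdot M$. So it suffices to prove $s\ge cN^2/t$. If $s\ge\la_k(M)/2$, this follows from (P1).

Otherwise $\tilde M=M'-sI\in\partial\Gamma_k$ has $\la_k(\tilde M)\ge\la_k(M)/2\ge cN$, so $N(\tilde M)\ge cN$ by (P3). Lemma \ref{ell}(ii) then gives $\tilde A\ge cN^2(M'+2NI)^{-2}$. The choice of $t$ implies $(M'+2NI)^{-1}e=\frac12Re$, and $|Re|\ge1/t$. Therefore
\[
0\le\tilde A\cdot M=s-t\langle\tilde Ae,e\rangle\le s-cN^2/t.
\]

\textit{Step 3.} By \eqref{Ngain}, $2N|z|^2\le Z/2+C_\delta\,A\cdot M$ for a suitable $C_\delta$, which means $Z\le2S$. By \eqref{diag},
\[
\langle AMz,Mz\rangle\le n\sum_iA_{ii}\la_i^2z_i^2\le C\big(Z\,A\cdot M+N^2\big).
\]
Using \eqref{Ngain} again and enlarging $C_\delta$, we obtain \eqref{CS}.
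\end{proof}

Define the closed convex set $\cK$ and the function $h$ by
\[
\cK=\{M\in\Gamma_k:F(M)\ge1\},\qquad h(A)=\inf_{M\in\cK}A\cdot M .
\]
On $\cA$ we have $0\le h\le C$. Let $\Pi$ be the projection onto $\ker A$. Testing $A\in\cA$ with $T\Pi+M'$ for large $T$, where $M'=-I$, $M'=sI$ with $s>0$, or $M'$ is any matrix on $(\ker A)^\perp$ with positive trace, gives respectively
\begin{equation}\label{kernel}
\begin{gathered}
\dim\ker A\le k-1,\qquad h(A)=0\ \text{ if }\dim\ker A>l,\\
A=(I-\Pi)/d\ \text{ if }\dim\ker A=k-1.
\end{gathered}
\end{equation}

\begin{lem}\label{gain}
Let $A$, $z$ and $S=S(M)$ be as in Lemma \ref{key}, and suppose that $\dim\ker A\le l+1$. There is $c>0$, depending on $A$, $z$ and $\delta$, such that
\[
\big(A\cdot M-h(A)\big)(1+S)\ge c\qquad\text{for all }M\in\cK.
\]
\end{lem}

\begin{proof}
\textit{Case (a)} $h(A)>0$. Take $e$ and $Z$ as above, but now $R=(M+(N+1)I)^{-1}$. Again let $t=1/\langle Re,e\rangle$ and $M'=M+t\,e\otimes e$. By Lemma \ref{ell}(i), $DF(M')\ge c(M'+(N+1)I)^{-2}$. Concavity gives
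\[
F(M')-F(M)\ge t\langle DF(M')e,e\rangle\ge ct|Re|^2\ge\frac ct\ge\frac{c\delta^2}{Z+4}.
\]
Since $A\cdot M=A\cdot M'\ge h(A)F(M')$ and $Z\le2S$, the claim follows.

\textit{Case (b)} $h(A)=0$. Suppose that $(A\cdot M)(1+S)\to0$ along a sequence in $\cK$. Then $N\to0$ by \eqref{CS}. Let $V$ be the span of the eigenvectors of $M$ with eigenvalue at least $1$. By \eqref{diag}, a subsequence of the spaces $V$ converges to a subspace of $\ker A$. So eventually $\la_j<1$ for $j\ge l+2$. If $\la_{l+1}\ge1$ along a subsequence, then $V\to\ker A$ along it, and $Z\ge\la_{l+1}\delta^2/4$. In either case $\la_{l+1}\le C(1+S)$, with $C$ depending also on $\delta$. By \eqref{gamma}, $Q_{l+1}\cdots Q_k\ge1$ and (P2),
\[
A\cdot M\ge\frac c{Q_{l+1}\cdots Q_{k-1}}\ge\frac c{\la_{l+1}\cdots\la_{k-1}}\ge\frac c{1+S},
\]
where an empty product equals $1$. This is a contradiction.
\end{proof}

\subsection{$k$-concave sets}

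\begin{lem}\label{sets}
A $k$-concave set $\Sigma\subset B_1$ has no compact component, and $\mathcal H^d(\Sigma\cap U)>0$ for every open set $U$ that meets $\Sigma$.
\end{lem}

\begin{proof}
A compact component has a compact, relatively open neighborhood in $\Sigma$. On it $|x|^2$ attains a local maximum, which is impossible.

Next let $v(x)=\sup_{y\in\Sigma}(x\cdot y-|y|^2/2)$, a convex function. Let $x$ be a point of twice differentiability close to a point of $\Sigma\cap U$. Then $y_0=Dv(x)\in\Sigma\cap U$ is the nearest point to $x$. Put $E=D^2v(x)+\e I$. Evaluating $v$ at $x+E^{-1}(y-y_0)$ shows that
\[
\tfrac12\langle E^{-1}(y-y_0),y-y_0\rangle+x\cdot y-\tfrac12|y|^2
\]
has a local maximum on $\Sigma$ at $y_0$. Its Hessian $E^{-1}-I$ belongs to $\Gamma_k$ for small $\e$ if $\dim\ker D^2v(x)\ge k$. Hence $D^2v$ has rank at least $d$ almost everywhere near that point. Up to a null set, $Dv$ is Lipschitz on each of countably many pieces. The coarea formula now shows that some projection of $\Sigma\cap U$ onto $d$ coordinates has positive measure.
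\end{proof}

\section{Pogorelov estimate and duality}\label{sec:3}

Put $\psi=f^{1/(k-l)}$. A continuous function $u$ is a viscosity solution of \eqref{eq} if $D^2\varphi(x)\in\psi(x)\cK$ for test functions touching $u$ from above at $x$, and $D^2\varphi(x)\notin\psi(x)\inte\cK$ for those touching from below. The Dirichlet problem in a ball with smooth data has a smooth admissible solution \cite{Tru1}. By comparison, on each smaller ball $u$ is a uniform limit of smooth solutions $u_j$ of $F(D^2u_j)=\psi_j$, where $\psi_j\to\psi$ uniformly and $\psi_j$ is bounded in $C^2$. The interior gradient estimate \cite{Tru2,CW,Chen} makes the $u_j$ locally uniformly Lipschitz. Hence $u$ is locally Lipschitz. By concavity, its mollifications satisfy locally
\begin{equation}\label{moll}
D^2u^\e(x)\in(\psi(x)-C\e)\,\cK.
\end{equation}

From now on $B=\overline B_r$ with $r<1$, and $x_0\in B_r$. We denote by $K\ge1$ a Lipschitz bound near $B$ for $u$ and the $u_j$. Constants may depend on $n$, $k$, $r$, $f$, $K$ and $\sup_B|u|$. Let
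\[
\cW=\{M:\text{ for some }T>0,\ M+T\xi\otimes\xi\in\inte\cK\text{ for all unit vectors }\xi\}.
\]
This is an open convex set containing $\cK$. A \emph{barrier} at $x_0$ is a function $w\in C^2(B)$ with
\[
D^2w\in\psi\,\cW\ \text{ in }B,\qquad w<u\ \text{ on }\partial B,\qquad w(x_0)>u(x_0).
\]

\begin{lem}\label{pog}
Suppose that there is a barrier at $x_0$. For any sequence of $C^4$ solutions $u_j\to u$ as above, $D^2u_j$ is bounded in a fixed neighborhood of $x_0$ for large $j$. In particular, $x_0$ is not singular.
\end{lem}

\begin{proof}
By compactness there are $T,\theta>0$ such that $D^2w+T\xi\otimes\xi-\theta I\in\psi_j\cK$ for all unit $\xi$ and large $j$. We drop the index $j$ and set $\eta=w-u$. Consider a maximum point of $\eta^\beta\la_1e^{a|Du|^2/2}$ in $\{\eta>0\}$, where $a=1/(4K^2)$ and $\beta\ge6$. We may assume that $D^2u$ is diagonal there and $\la_1\ge1$. By concavity,
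\[
\sum_iF^{ii}\eta_{ii}\ge\theta\sum_iF^{ii}-TF^{11},\qquad \sum_iF^{ii}\ge F(I).
\]
For a suitable constant, $b=\mathrm{const}-\beta\log\eta-\frac a2|Du|^2$ touches $\log\la_1$ from above. By \cite[Lemma 5]{BCD}, $u_{11i}=\la_1b_i$, $b_p=0$ if $p>1$ and $\la_p=\la_1$, and
\[
b_{ii}\ge\frac{u_{11ii}}{\la_1}+\frac2{\la_1}\sum_{\la_p<\la_1}\frac{u_{1pi}^2}{\la_1-\la_p}-b_i^2.
\]
Differentiating the equation twice and using concavity, we have
\[
\sum_iF^{ii}u_{ii11}\ge\psi_{11}+2\sum_{\la_p<\la_1}\frac{F^{pp}-F^{11}}{\la_1-\la_p}u_{11p}^2.
\]
Let $J=\{i>1:\la_i\ge-\la_1/2\}$. Adding these inequalities as in \cite{QY} gives
\begin{align*}
\sum_iF^{ii}b_{ii}&\ge\sum_{\la_p<\la_1}\frac{\la_1+\la_p}{\la_1-\la_p}F^{pp}b_p^2-F^{11}b_1^2-C\\
&\ge\frac13\sum_{i\in J}F^{ii}b_i^2-\sum_{i\notin J}F^{ii}b_i^2-C.
\end{align*}
On the other hand, $b_i=-\beta\eta_i/\eta-au_i\la_i$ and
\[
\sum_iF^{ii}b_{ii}\le\sum_iF^{ii}\Big(-\frac{\beta\eta_{ii}}\eta+\frac{\beta\eta_i^2}{\eta^2}-a\la_i^2\Big)+C.
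\]
For $i\in J$ use $\beta\eta_i^2/\eta^2\le b_i^2/3+a\la_i^2/2$. For $i\notin J$ use $b_i^2\le2\beta^2\eta_i^2/\eta^2+a\la_i^2/2$. With constants now depending on $w$, we arrive at
\[
0\ge\frac{\beta\theta F(I)}\eta-C-\frac{\beta TF^{11}}\eta+\sum_{i\notin J}F^{ii}\Big(\frac a2\la_i^2-\frac{C_\beta}{\eta^2}\Big).
\]
Fix $\beta$ so that the first two terms have a positive sum. Since $1\notin J$ and $|\la_i|\ge\la_1/2$ for $i\notin J$, we get $\eta\la_1\le C$ at the maximum point. This bounds $\la_1$ near $x_0$, and hence $|D^2u|$, because $\Delta u>0$. The last assertion follows from the Evans--Krylov theorem \cite{CC}.
\end{proof}

\begin{lem}\label{dual}
Suppose that there is no barrier at $x_0$. Then there are a probability measure $\mu$ on $\partial B$, a measure $m$ on $B$ of mass at most $1$, and a Borel map $A:B\to\cA$ such that, with $\cL\varphi=A\cdot D^2\varphi$,
\begin{gather}
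\int\cL\varphi\,dm=\int\varphi\,d\mu-\varphi(x_0)\qquad\text{for all }\varphi\in C^2(B),\label{green}\\
\int u\,d\mu-u(x_0)=\int\psi\,h(A)\,dm,\label{tight}
\end{gather}
and $\det A=0$ holds $m$-almost everywhere.
\end{lem}

\begin{proof}
Consider pairs $(M,g)$, where $M$ is a continuous field of symmetric matrices on $B$ and $g\in C(\partial B)$. The set
\[
\mathcal U=\{(M,g):M\in\psi\cW\text{ in }B,\ g<u-u(x_0)\text{ on }\partial B\}
\]
is open and convex. By assumption it misses the subspace of pairs $(D^2\varphi,\varphi-\varphi(x_0))$. So some continuous linear functional vanishes on that subspace and is positive on $\mathcal U$. The set $\mathcal U$ is preserved by increasing $M$ and by decreasing $g$. Hence the functional has the form $\int A\cdot M\,dm-\int g\,d\mu$ with $m,\mu\ge0$, $A\ge0$ and $\tr A=1$. Testing with $\varphi=|x|^2$ shows that $\mu\ne0$. After normalization we obtain \eqref{green} and $m(B)\le1$.

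Let $h_*(A)=\inf_{\cW}A\cdot M\le h(A)$. As $\cW$ is convex, a Borel field with finitely many values in $\cW$ can be approximated in $L^1(m)$ by continuous fields in $\cW$, using partitions of unity. Positivity on $\mathcal U$ therefore gives
\[
\int u\,d\mu-u(x_0)\le\int\psi\,h_*(A)\,dm.
\]
In particular $h_*(A)>-\infty$ almost everywhere, so we may assume $A\in\cA$. Applying \eqref{green} to $u^\e$ and using \eqref{moll}, we get $\int u\,d\mu-u(x_0)\ge\int\psi h(A)\,dm$. This proves \eqref{tight}, and also that $h_*(A)=h(A)$ almost everywhere.

It remains to show that $h_*(A)<h(A)$ when $A\in\cA$ is positive definite. If $A\cdot M>0$ on $\overline\Gamma_k\setminus\{0\}$, then $h(A)$ is attained at a point of the open set $\cW$, and we are done. Otherwise $A\cdot M=0$ for some nonzero $M\in\partial\Gamma_k$, and necessarily $N(M)>0$. By Lemma \ref{ell}(ii), $M+\xi\otimes\xi\in\Gamma_k$ for all unit $\xi$. Hence $t(M-\theta I)\in\cW$ for some $\theta>0$ and all large $t$. Thus $h_*(A)=-\infty$.
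\end{proof}

\begin{lem}\label{supp}
We have $\{x_0\}\cup\supp\mu\subset\supp m$. Let $x_1\in\supp m\setminus\supp\mu$, and let $\varphi\in C^2$ satisfy $\cL\varphi\ge c>0$ almost everywhere near $x_1$. Then $\varphi|_{\supp m}$ has no local maximum at $x_1$. In particular, $B_r\cap\supp m$ is $k$-concave.
\end{lem}

\begin{proof}
For the inclusion, insert small bump functions into \eqref{green}. Suppose that $x_1$ is a local maximum. We may assume it is strict, after subtracting $|x-x_1|^4$. For $t$ slightly less than $\varphi(x_1)$, multiply $(\varphi-t)_+^3$ by a cutoff which equals $1$ near $x_1$ and vanishes on $\supp\mu$. The product $\Phi\ge0$ satisfies $\int\cL\Phi\,dm>0$ and $\int\Phi\,d\mu=0$, contrary to \eqref{green}. The last assertion follows from \eqref{gamma}.
\end{proof}

\section{The singular set}\label{sec:4}

Throughout this section $A$, $m$ and $\mu$ are given by Lemma \ref{dual}. For $x,y\in B$ and $0\le t\le\frac12$ we write
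\[
z=y-x,\qquad x_t=x+tz,\qquad M_t=D^2u^\e(x_t).
\]
We denote by $z^\perp$ the projection of $z$ onto $\ker A(x)$, and by $S_t$ the quantity $S(M_t)$ of Lemma \ref{key}. Since $\frac d{dt}Du^\e(x_t)=M_tz$,
\begin{equation}\label{tele}
\int_{t_1}^{t_2}S_t\,dt\le4K+C_\delta\int_{t_1}^{t_2}A\cdot M_t\,dt\qquad\text{if }|z^\perp|\ge\delta.
\end{equation}

\begin{lem}\label{rank}
We have $\dim\ker A\ge l+2$ almost everywhere. Moreover $\int u\,d\mu=u(x_0)$,
\begin{equation}\label{small}
\int A\cdot M_t\,dm(x)\le C(t+\e),
\end{equation}
and every point of $B_r\cap\supp m$ is singular.
\end{lem}

\begin{proof}
Fix $y$. The function $x\mapsto u^\e(x_t)$ differs from $u$ by at most $C(t+\e)$, and its Hessian is $(1-t)^2M_t$. Put $\beta_t=A\cdot M_t-(\psi(x_t)-C\e)h(A)$, which is nonnegative by \eqref{moll}. Then \eqref{green} and \eqref{tight} give
\begin{equation}\label{beta}
\int\beta_t\,dm\le C(t+\e).
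\end{equation}
With $\ell=\log\frac1{2\e}$, it follows that
\[
\Theta_\e(x)=\frac1\ell\int_\e^{1/2}\frac{\beta_t}{t^2}\,dt+\int_\e^{1/2}\beta_t\,dt
\]
is bounded in $L^1(m)$ as $\e\to0$.

Let $x$ be a point with $\dim\ker A\le l+1$ and $z^\perp\ne0$. Lemma \ref{gain}, applied to $M_t/(\psi(x_t)-C\e)$, gives $1/\beta_t\le C(x)(1+S_t)$. By the Cauchy--Schwarz inequality and \eqref{tele},
\[
\ell^2\le\int_\e^{1/2}\frac{\beta_t}{t^2}\,dt\int_\e^{1/2}\frac{dt}{\beta_t}\le C(x)\,\ell\,\Theta_\e(1+\Theta_\e).
\]
So $\Theta_\e(x)\to\infty$, and by Fatou's lemma these points form a null set. Now let $y$ run through $n+1$ affinely independent points. Since $\ker A\ne0$, one of them has $z^\perp\ne0$. This proves the first assertion.

By \eqref{kernel}, $h(A)=0$ almost everywhere. So \eqref{tight} gives $\int u\,d\mu=u(x_0)$, and \eqref{beta} becomes \eqref{small}. If $u$ were $C^2$ near a point of $\supp m$, then $\cL u^\e\ge c>0$ near that point, contradicting \eqref{small} with $t=0$.
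\end{proof}

For an integer $J$ put $s_1=e^{-2J}$ and $s_2=e^{-J}$, and define
\[
H_J(x,\zeta)=\frac1J\int_{s_1}^{s_2}\frac{u(x+s\zeta)-u(x)}s\,\frac{ds}s .
\]
Here $ds/(Js)$ is a probability measure. On any bounded set of $\zeta$, the function $H_J(x,\cdot)$ is defined and $K$-Lipschitz for large $J$, and it vanishes at $0$. Let $H_J^\e$ be the same expression for $u^\e$. We call $x$ \emph{good} if a subsequence of $H_J(x,\cdot)$ converges locally uniformly to a convex function. This property depends only on $u$ and $x$.

\begin{lem}\label{good}
With respect to $m$, almost every point is good.
\end{lem}

\begin{proof}
Applying \eqref{green} to $u^\e(\cdot+s\zeta)$ gives $\int A\cdot D^2u^\e(x+s\zeta)\,dm\le C(s|\zeta|+\e)$. Also,
\[
D^2_\zeta H_J^\e=\frac1J\int_{s_1}^{s_2}D^2u^\e(x+s\zeta)\,ds\in\Gamma_k.
\]
Take $0\le\varphi\in C_c^\infty(\R^n)$, integrate by parts in $\zeta$, and let $\e\to0$. We find that
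\[
I_J(x)=\int H_J(x,\zeta)\,A(x)\cdot D^2\varphi(\zeta)\,d\zeta\ge0,\qquad\int I_J\,dm\le C_\varphi e^{-J}.
\]
Hence, for almost every $x$, $I_J(x)\to0$ for a countable family of $\varphi$ whose positivity sets cover $\R^n$. Let $H$ be any subsequential limit of $H_J(x,\cdot)$. Then $A(x)\cdot D^2H$ is a nonnegative measure, and it vanishes. So the Hessians $M$ of the mollifications of $H$ lie in $\overline\Gamma_k$ and satisfy $A(x)\cdot M=0$. As $\ker A(x)\ne0$, \eqref{CS} gives $N(M)=0$. Thus $H$ is convex.
\end{proof}

\begin{lem}\label{affine}
If $x_0$ is good, there is an affine function $L$ such that $u=L$ on $\supp m$ and $DL\in\partial u(x)$ for all $x\in B_r\cap\supp m$.
\end{lem}

\begin{proof}
Let $H_J(x_0,\cdot)\to H$ along a sequence $J\to\infty$, with $H$ convex. Choose a subgradient $p$ of $H$ at $0$ and put $L(y)=u(x_0)+p\cdot(y-x_0)$. Take $\e=s_1^2$ and define
\[
g_y(x)=u^\e(x)+H_J^\e(x,y-x)=\frac1J\int_{s_1}^{s_2}\frac{u^\e(x_s)-(1-s)u^\e(x)}s\,\frac{ds}s .
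\]

\textit{Step 1. Uniform bounds.} We have $|g_y|\le C$ and $\cL g_y\ge-s_1^{-1}\cL u^\e$. So \eqref{small} gives
\begin{equation}\label{neg}
\int(\cL g_y)^-\,dm\le Cs_1 .
\end{equation}
By \eqref{green}, it follows that $\int|\cL g_y|\,dm\le C$. Write $|v|_A^2=\langle Av,v\rangle$. Applying \eqref{green} to $g_y^2$, we obtain
\begin{equation}\label{energy}
\int|Dg_y|_A^2\,dm\le C.
\end{equation}

\textit{Step 2. A pointwise bound.} Put $\bar t=\max\{t,s_1\}$ and
\[
\Lambda(x,y)=\int_0^{s_2}\frac{A\cdot M_t}{\bar t^{\,2}}\,dt .
\]
By \eqref{small}, $\int\Lambda\,dm\le CJ$. We claim that
\begin{equation}\label{point}
|Dg_y|_A\le C(\delta)\frac{\sqrt\Lambda}J\qquad\text{if }|z^\perp|\ge\delta .
\end{equation}
Differentiating $g_y$ and using $Du^\e(x_s)-Du^\e(x)=\int_0^sM_tz\,dt$, we have
\[
Dg_y=\int_0^{s_2}\omega(t)M_tz\,dt,\qquad\omega(t)=\frac1J\int_{\bar t}^{s_2}\frac{1-s}{s^2}\,ds\le\frac1{J\bar t}.
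\]
The weight $\omega$ is nonincreasing and vanishes at $s_2$. Integration by parts therefore gives
\begin{equation}\label{tail}
\Big|\int_\tau^{s_2}\omega(t)M_tz\,dt\Big|\le2K\omega(\tau),\qquad0\le\tau\le s_2.
\end{equation}
If $\Lambda\ge s_1^{-2}$, then \eqref{tail} with $\tau=0$ proves \eqref{point}. Otherwise take $\tau=\min\{\Lambda^{-1/2},s_2\}\ge s_1$. Then the right side of \eqref{tail} is at most $2K\sqrt\Lambda/J$. Moreover $\int_0^\tau A\cdot M_t\,dt\le\tau^2\Lambda\le1$, so \eqref{tele} yields $\int_0^\tau S_t\,dt\le C(\delta)$. By Lemma \ref{key},
\[
\int_0^\tau\omega\,|M_tz|_A\,dt\le\Big(C_\delta\int_0^\tau S_t\,dt\Big)^{1/2}\Big(\int_0^\tau\omega^2A\cdot M_t\,dt\Big)^{1/2}\le C(\delta)\frac{\sqrt\Lambda}J .
\]
This proves \eqref{point}.

\textit{Step 3. Averaging in $y$.} Fix a bounded probability density $\varrho$ on $B$, and let $g=\int g_y\,\varrho(y)\,dy$. Since $\ker A(x)\ne0$, the set $\{y:|z^\perp|<\delta\}$ lies in a slab of width $2\delta$. So its $\varrho$-measure is at most $C_\varrho\delta$. Splitting the integral over $y$ and using \eqref{point} and the Cauchy--Schwarz inequality, we get
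\[
|Dg|_A^2\le\frac{C(\delta)}{J^2}\int\Lambda\,\varrho\,dy+C_\varrho\,\delta\int|Dg_y|_A^2\,\varrho\,dy .
\]
By \eqref{energy}, $\int|Dg|_A^2\,dm\le C(\delta)/J+C_\varrho\delta$. As $\delta$ is arbitrary,
\begin{equation}\label{vanish}
\int|Dg|_A^2\,dm\to0\qquad\text{as }J\to\infty.
\end{equation}

\textit{Step 4. Comparison of tangent planes.} Let $\chi(t)=(g(x_0)-t)_+^3$ and $\phi=r^2-|x|^2$, so that $\cL\phi=-2$. The function $\phi\,\chi(g)$ vanishes at $x_0$ and on $\partial B$. By \eqref{green},
\[
2\int\chi(g)\,dm=\int\Big(\phi\chi'(g)\,\cL g+\phi\chi''(g)|Dg|_A^2+2\chi'(g)\langle ADg,D\phi\rangle\Big)dm .
\]
Since $\chi'\le0$, \eqref{neg} and \eqref{vanish} show that $\int\chi(g)\,dm\to0$. We also have $|H_J^\e-H_J|\le Cs_1$, so $\lim g(x_0)\ge\int L\varrho\,dy$. By Fatou's lemma, $\limsup g(x)\ge\int L\varrho\,dy$ for almost every $x$.

Let $u^\circ(x;z)$ be the generalized directional derivative, that is, the upper limit of $(u(x'+sz)-u(x'))/s$ as $x'\to x$ and $s\downarrow0$. It is upper semicontinuous, Lipschitz in $z$, and equal to the support function of $\partial u(x)$; see \cite{Cla}. Clearly $\limsup g_y(x)\le u(x)+u^\circ(x;y-x)$. Let $\varrho$ run through a countable family concentrating at a dense set of points. We conclude that
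\begin{equation}\label{planes}
u(x)+u^\circ(x;y-x)\ge L(y)\qquad\text{for all }y\in B.
\end{equation}
This holds first for almost every $x$, and then for all $x\in\supp m$ by upper semicontinuity.

\textit{Step 5. Conclusion.} Taking $y=x$ in \eqref{planes} gives $u\ge L$ on $\supp m$, which contains $\supp\mu$. By Lemma \ref{rank} and \eqref{green}, $\int(u-L)\,d\mu=0$. Hence $u=L$ on $\supp\mu$. By Lemma \ref{supp}, the maximum of $u^\e-L+\e|x|^2$ over $\supp m$ is attained on $\supp\mu$. Letting $\e\to0$ gives $u=L$ on $\supp m$. Now \eqref{planes} says that $u^\circ(x;y-x)\ge p\cdot(y-x)$ for all $y\in B$. For $x\in B_r$ this means $p\in\partial u(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $u=L$ on a $k$-concave set containing $x_0$. If $u$ were $C^2$ near $x_0$, then $u-L-\e|x-x_0|^2$ would have a local maximum on that set at $x_0$, with Hessian in $\Gamma_k$ for small $\e$. So $x_0$ is singular.

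Conversely, let $x_0$ be singular. By Lemma \ref{pog} there is no barrier at $x_0$, so Lemma \ref{dual} applies, and $m\ne0$. Lemma \ref{rank} and \eqref{kernel} force $l+2\le k-1$. This settles the case $k-l\le2$.

By Lemmas \ref{supp}, \ref{rank} and \ref{good}, there are good singular points $x_i\to x_0$. Choose radii $r_i\to1$ with $r_i>|x_i|$. Apply Lemmas \ref{pog} and \ref{dual} at $x_i$ in $\overline B_{r_i}$, and let $m_i$ be the resulting measure. By Lemmas \ref{supp} and \ref{affine}, $\Sigma_i=B_{r_i}\cap\supp m_i$ is $k$-concave and contains $x_i$. On it we have $u=L_i$ and $DL_i\in\partial u$ for an affine function $L_i$. If $k-l=3$, then $A$ is $1/d$ times a projection of rank $d$ almost everywhere, by Lemma \ref{rank} and \eqref{kernel}. In that case Lemma \ref{supp} shows that $\Sigma_i$ is a minimal set of dimension $d$.

Along a subsequence, $L_i\to L$ and the $\Sigma_i$ converge locally in the Hausdorff sense to a relatively closed set $\Sigma\ni x_0$ in $B_1$. A strict local maximum on $\Sigma$ is a limit of local maxima on the $\Sigma_i$. So $\Sigma$ is $k$-concave, and it is minimal if $k-l=3$. Finally, $u=L$ and $DL\in\partial u$ on $\Sigma$, because $\partial u$ has a closed graph.
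\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Otherwise there are solutions $u_j$ with $|D^2u_j(0)|\to\infty$ for which the second alternative fails. By the gradient estimate, a subsequence converges locally uniformly to a viscosity solution $u$ with a positive $C^{1,1}$ right-hand side. By Lemma \ref{pog}, $u$ has no barrier at $0$. By Lemmas \ref{dual}, \ref{supp} and \ref{rank}, the origin is singular. The pair $(\Sigma,L)$ given by Theorem \ref{main} then satisfies the second alternative for large $j$, a contradiction.
\end{proof}

\section{Curved singular sets}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{curved}]
We bend the subsolutions of \cite{Pog,Urb1,Lu} along $\Sigma$. The equation is invariant under $u\mapsto R^2u(\cdot/R)$. So we may assume that $\Sigma$ is closed in $B_2$, that its curvature is at most a small number $\e$, and that $r=\dist(\cdot,\Sigma)$ is smooth in $B_1\setminus\Sigma$. Put
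\[
\alpha=2-\frac2{k-l}\in(1,2),\qquad w=r^\alpha(1+|x|^2).
\]
The eigenvalues of $D^2r$ are $0$ in the direction $Dr$, then $1/r$ in the other $k-2$ normal directions, and $-\kappa_i/(1-r\kappa_i)$ for $1\le i\le d$. Here $\kappa_i$ are the principal curvatures of $\Sigma$ at the nearest point in the direction $Dr$. For $|x|\le\rho$ with $\rho$ small,
\[
2\alpha r^{\alpha-1}(Dr\otimes x+x\otimes Dr)\ge-\tfrac12\alpha(\alpha-1)r^{\alpha-2}Dr\otimes Dr-r^\alpha I .
\]
Hence, in $B_\rho\setminus\Sigma$, $D^2w$ dominates a matrix with eigenvalues $\la=(t,\dots,t,\tau_1,\dots,\tau_d)$. Here $t=\frac12\alpha(\alpha-1)r^{\alpha-2}$ occurs $k-1$ times, and
\[
\tau_i=r^\alpha-\alpha(1+|x|^2)r^{\alpha-1}\frac{\kappa_i}{1-r\kappa_i}.
\]
Since $\sum_i\kappa_i=0$ and $r\le\rho$,
\[
\s_1(\tau)\ge(d-C\e^2)r^\alpha,\qquad\frac{|\tau|}t\le C\rho,\qquad\frac{|\tau|^2}t\le C(\e^2+\rho^2)r^\alpha .
\]
For small $\e$ and $\rho$ it follows that $t^j/2\le\s_j(\la)\le Ct^j$ for $j<k$, and
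\[
\s_k(\la)\ge t^{k-1}\big(\s_1(\tau)-C|\tau|^2/t\big)\ge\tfrac12t^{k-1}r^\alpha .
\]
Thus $\la\in\Gamma_k$ and $\s_k/\s_l\ge ct^{k-l-1}r^\alpha=c'>0$, by the choice of $\alpha$. Fix $a>0$ so large that $F(aD^2w)>1$ in $B_\rho\setminus\Sigma$.

Let $u_j$ be smooth admissible solutions of $F(D^2u_j)=1$ in $B_\rho$ whose boundary values converge uniformly to $aw$. By comparison they converge uniformly to a viscosity solution $u$. The function $aw-u_j$ has no interior maximum off $\Sigma$, since $aw$ is a strict subsolution there. It has none on $\Sigma$ either, since $\alpha<2$. Hence $u\ge aw\ge ar^\alpha$. On the other hand, $\Sigma$ is minimal, so $\Delta_\Sigma u_j$ is the trace of $D^2u_j$ on the tangent plane. This trace is nonnegative by (P1). The maximum principle on $\Sigma\cap B_\rho$ gives $u\le0$ there. So $u=0$ on $\Sigma$, and the lower bound $u\ge ar^\alpha$ shows that $u$ is not $C^2$ near any point of $\Sigma$.
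\end{proof}

\end{document}
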